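\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,latexsym}
\usepackage{fullpage}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\def\A{\mathbb{A}}
\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\tG{\widetilde{G}}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Res}{Res}

\begin{document}

\title{On the discrete spectrum and its Fourier coefficients for covers of $GL_m(D)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Let $D$ be a central division algebra of degree $d$ over a number field, and let $\tG_m$ be the
$n$-fold cover of Savin type of the adelic points of $GL_m(D)$, $n\ge1$. We show that the genuine
discrete automorphic spectrum of $\tG_m$ satisfies multiplicity one and strong multiplicity one, and
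that it consists of Speh representations $\Delta(\sigma,b)$ with $\sigma$ cuspidal. We also determine
the unipotent orbit attached to each of these representations. It is governed by a positive integer
$k$: the Eisenstein series formed from two copies of $\sigma$ has its pole at $s=d/k$, and
$\Delta(\sigma,b)$ is generic exactly when $b\le k$.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

The discrete automorphic spectrum of the general linear group over a number field is known. By the
theorem of M\oe glin and Waldspurger \cite{M-W1} it is the multiplicity free sum of the Speh
representations $\Delta(\tau,b)$, where $\tau$ is a cuspidal representation of some $GL_N(\A)$. The
largest unipotent orbit supporting a Fourier coefficient of $\Delta(\tau,b)$ is $(N^b)$ (Ginzburg
\cite{G}, Jiang-Liu \cite{J-L}). For the inner forms $GL_m(D)$, the classification and the multiplicity
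one theorems were obtained by Badulescu \cite{Ba} and Badulescu-Renard \cite{B-R} through a comparison of
trace formulas. Cai \cite{C2} studied the family of discrete representations of $GL_m(D)$ for which a
rectangular orbit is expected, and proved local uniqueness and global non-vanishing results for it.

Our purpose is to classify the discrete spectrum of metaplectic covers of the inner forms, and to find
the orbit of every discrete representation. Neither of the usual tools is at hand. Local Whittaker
models are not unique, and $GL_1(D)$ has no unipotent subgroups along which to expand. As for the trace
formula, the metaplectic correspondence of Flicker \cite{Fl} and Flicker-Kazhdan \cite{F-K} concerns the
split group, and in higher rank it carries local hypotheses. The theta representations of
Kazhdan-Patterson \cite{K-P} and their orbits (Cai \cite{C1}) are understood, but residues built from
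general cusp forms have been treated on the basis of conjectures. See Suzuki \cite{Su} and, for their role
in doubling integrals, Kaplan \cite{Ka} and Cai \cite{C3}. The corresponding $p$-adic questions for
covers of the split group are treated in Kaplan-Lapid-Zou \cite{K-L-Z} and Gao-Wang-Zou \cite{G-W-Z}.

We solve both problems for covers of Savin type, with no condition on the division algebra, the degree of
the cover, or the local components. Theorem~\ref{th1} gives the classification, multiplicity one and strong
multiplicity one. It rests on the positivity of the residues of intertwining operators, and on a procedure
which lengthens a discrete representation by one cuspidal factor. Theorem~\ref{th2} gives the orbits. Here
we compute one Fourier coefficient in two ways and compare the actions of a torus. This argument is taken
from Friedberg-Ginzburg \cite{F-G}, and it has a local precursor in Bernstein-Zelevinsky \cite{B-Z}. It
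locates the first Speh representation that is not generic. We combine it with a mean square inequality,
based on the unfolding of Jacquet-Shalika \cite{J-S}, which shows that there is such a representation and
that no later one is generic. For the linear group, Theorem~\ref{th1} is the known theorem of \cite{Ba},
\cite{B-R}, while Theorem~\ref{th2} expresses the orbit of any discrete representation in terms of its
Jacquet-Langlands transfer (Corollary~\ref{cor}).

The covers we consider are those in which the blocks of a Levi subgroup commute. We do not treat covers
without this property, such as the general Kazhdan-Patterson cover. Nor do we construct a Shimura lift.
For $n>1$ the integer $k$ is characterized by the pole of an Eisenstein series, or of a partial
Rankin-Selberg $L$-function, and not by a transfer to a linear group.

\section{Notation and Preliminaries}\label{notation}

Let $n\ge1$, and let $F$ be a number field containing the group $\mu_n$ of all $n$-th roots of unity. Fix an
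embedding $\mu_n\subset\C^\times$. Let $D$ be a central division algebra over $F$ of dimension $d^2$. Put
$G_m=GL_m(D)$, and let $\nu$ be the adelic absolute value of the reduced norm. We embed $\R_{>0}$ in the
archimedean center of $D_\A^\times$ so that multiplication by $t$ has module $t$ on $D_\A$. Thus
$\nu(t)=t^{1/d}$. Standard parabolic subgroups of $G_m$ correspond to compositions of $m$. The one of type
$(a,c)$ has modulus character
$$\delta(\diag(g_1,g_2))=\nu(g_1)^{dc}\nu(g_2)^{-da}.$$

The action of $G_m$ on the direct sum of the $F$-vector space $D^m$ and its dual defines an embedding
$G_m\to SL_{2md^2}$. Let $\tG_m$ be the pullback to $G_m(\A)$ of Matsumoto's $n$-fold cover of
$SL_{2md^2}(\A)$ \cite{Ma}. When $D=F$ this is Savin's cover (see \cite{Ka}). It splits canonically over
$G_m(F)$, over unipotent subgroups and over the central subgroup $\R_{>0}$. Special linear groups over $F$
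and its completions are perfect. Hence the inverse images of two diagonal blocks commute, and each is
canonically isomorphic to the cover of its own size. It follows that the inverse image of a standard Levi
subgroup is the product of the groups $\tG_{m_i}$ amalgamated over $\mu_n$, and that conjugation by a block
permutation matrix permutes the factors.

All representations are genuine, and $\times$ denotes normalized parabolic induction. By a
\emph{discrete} representation of $\tG_m$ we mean an irreducible space of automorphic forms in
$L^2(\R_{>0}G_m(F)\backslash\tG_m)$. It is \emph{cuspidal} if it consists of cusp forms. Two representations
are \emph{nearly equivalent} if their local components are isomorphic at almost all places.

The cuspidal part of a constant term of an automorphic form is a finite sum of elements of spaces
$\sigma_1\nu^{x_1}\times\cdots\times\sigma_b\nu^{x_b}$, multiplied by polynomials in the functions $\log\nu$
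on the blocks. Here $\sigma_i$ is cuspidal on $\tG_{m_i}$ and $x_i\in\C$. We call these sums the cuspidal
components of the form, and we call the sequences
$e=(\sigma_1\nu^{x_1},\ldots,\sigma_b\nu^{x_b})$ that occur its \emph{exponents}. If $e$ is an exponent of
an irreducible representation $\pi$, then taking a coefficient of top degree in the polynomial embeds $\pi$
in the corresponding induced representation. The integers $m_1+\cdots+m_i$, $0\le i\le b$, are the
\emph{nodes} of $e$. Let $p_e$ be the continuous function on $[0,m]$ which vanishes at $0$ and has slope
$\Re(x_i)$ on the $i$-th interval between nodes. Finally, write
$$M(\pi_1,\pi_2;s):\pi_1\nu^s\times\pi_2\to\pi_2\times\pi_1\nu^s$$
for the standard intertwining operator.

We collect the facts that we need from M\oe glin-Waldspurger \cite{M-W2}, where finite central covers are
allowed throughout.

\begin{lemma}\label{MW}
\begin{enumerate}
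\item[(a)] {\rm (I.3.4, I.4.11)} A nonzero automorphic form has an exponent. A form invariant under
$\R_{>0}$ is square integrable if and only if, for each of its exponents $e$, the function $p_e$ is
negative at all nodes other than $0$ and $m$.
\item[(b)] {\rm (III.2, III.3)} The space of square integrable automorphic forms is a direct sum of
subrepresentations, in each of which all exponents are orderings of a single multiset, called the support.
The support is stable under $\sigma\nu^x\mapsto\sigma\nu^{-\bar x}$.
\item[(c)] {\rm (IV.3)} Let $\sigma,\sigma'$ be cuspidal. In $\Re(s)>0$ the operator $M(\sigma,\sigma';s)$
has finitely many poles, all real and simple, and away from them it is bounded in vertical strips. At such
a pole, the residue of the Eisenstein series $E(f)$, $f\in\sigma\nu^{s/2}\times\sigma'\nu^{-s/2}$, is square
integrable and has constant term $\Res Mf$. Moreover
$$\|\Res E(f)\|^2=C\,\langle\Res Mf,f\rangle,\qquad C>0,$$
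where the right side is zero if $\sigma$ and $\sigma'$ live on groups of different sizes.
\item[(d)] {\rm (VI.2)} Eisenstein series induced from discrete representations have meromorphic continuation.
\end{enumerate}
\end{lemma}

Until Theorem~\ref{th1} is proved, a discrete representation will always be taken inside one of the
summands in (b), so that it has a support.

Next we recall the unramified theory. At almost every place $v$, the local group is the Brylinski-Deligne
cover \cite{B-D} of $GL_{md}(F_v)$ attached to the quadratic form $\pm d\sum y_i^2$. Put
$n_0=n/\gcd(n,2d)$. An unramified representation has Satake parameters $a_1,\ldots,a_{md}$. These are the
values of its inducing character on the Weyl conjugates of a lift of $\diag(\varpi_v^{n_0},1,\ldots,1)$,
the lift being fixed once for $m=1$. The parameters are compatible with induction, and twisting by $\nu^s$
multiplies them by $q_v^{-n_0s}$. For a unitary representation $\{a_i^{-1}\}=\{\bar a_i\}$. If
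$\pi_{1,v}$, $\pi_{2,v}$ have parameters $a_{i,v}$, $a'_{j,v}$ for $v$ outside a finite set $S$, put
$$L^S(s,\pi_1\times\pi_2^\vee)=\prod_{v\notin S}\prod_{i,j}\Bigl(1-\frac{a_{i,v}}{a'_{j,v}}q_v^{-s}\Bigr)^{-1},
\qquad
c^S(\pi_1,\pi_2;s)=\frac{L^S(n_0s,\pi_1\times\pi_2^\vee)}{L^S(n_0s+1,\pi_1\times\pi_2^\vee)}.$$
By the Gindikin-Karpelevich formula (McNamara \cite{Mc}, Gao \cite{Gao}), on vectors unramified outside $S$
the operator $M(\pi_1,\pi_2;s)$ is $c^S(\pi_1,\pi_2;s)$ times the product of the local operators $M_v$,
$v\in S$.

The local operators are meromorphic (Li \cite{Li}), and at archimedean places they form a meromorphic family
of continuous operators on smooth vectors (Vogan-Wallach \cite{V-W}). They vanish at no point, as one sees
from sections with compact support in the open cell. So whenever the global operator is meromorphic, the
same is true of $c^S$, and hence of $L^S$ by the iteration of Langlands \cite{La}. Writing $\ord$ for the
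order of the pole at a given point (negative for a zero), we obtain
\begin{equation}\label{order}
\ord M(\pi_1,\pi_2;s)=\ord c^S(\pi_1,\pi_2;s)+\sum_{v\in S}\ord M_v(\pi_{1,v},\pi_{2,v};s),
\qquad \ord M_v\ge0.
\end{equation}
On the left $M$ is restricted to vectors unramified outside $S$. This does not change its order once $S$ is
large enough.

\begin{proposition}\label{prop1}
Let $\sigma,\sigma'$ be cuspidal.
\begin{enumerate}
\item[(a)] The series $L^S(s,\sigma\times\sigma^\vee)$ has a positive abscissa of convergence $\alpha$ and
a pole at $\alpha$. The operator $M(\sigma,\sigma;s)$ has a pole at $\alpha/n_0$.
\item[(b)] If $\sigma\ne\sigma'$ as spaces of functions, then they are not nearly equivalent, and
$M(\sigma,\sigma';s)$ is holomorphic for $\Re(s)>0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\sigma$ be a representation of $\tG_r$. For $\Re(s)$ large we have
$$\log L^S(s,\sigma\times\sigma^\vee)=\sum_{v\notin S}\sum_{j\ge1}\frac{1}{j}\Bigl|\sum_ia_{i,v}^j\Bigr|^2q_v^{-js}.$$
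Since $|\prod_ia_{i,v}|=1$, Newton's identities show that one of the first $rd$ power sums is bounded below
in absolute value by a positive constant depending only on $rd$. Thus the series diverges at $s=1/(rd)$, and
its abscissa $\alpha$ is positive. Its exponential has nonnegative coefficients and the same abscissa. Being
meromorphic, it has a pole at $\alpha$ by Landau's theorem, and it is finite and nonzero for $s>\alpha$. By
\eqref{order}, $M(\sigma,\sigma';s)$ has a pole at $\alpha/n_0$ for every cuspidal $\sigma'$ nearly
equivalent to $\sigma$. In particular (a) holds.

Now suppose that $\sigma$ and $\sigma'$ are orthogonal, or live on groups of different sizes. The residue of
$M(\sigma,\sigma';s)$ at a point with $\Re(s)>0$ carries functions induced from $\sigma\otimes\sigma'$ to
functions induced from $\sigma'\otimes\sigma$. Hence $\langle\Res Mf,f\rangle=0$, and the residue vanishes by
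Lemma~\ref{MW}(c).

If $\sigma\ne\sigma'$ were nearly equivalent, we could replace $\sigma'$ by the orthogonal complement of
$\sigma$ in $\sigma+\sigma'$, and the two preceding paragraphs would contradict each other. So distinct
cuspidal representations are not nearly equivalent. They are therefore orthogonal, and (b) follows.
\end{proof}

Let $s_\sigma>0$ be the largest pole of $M(\sigma,\sigma;s)$. For every $S$, the function
$c^S(\sigma,\sigma;s)$ is finite and nonzero at all real $s>s_\sigma$. We do not yet know that the pole at
$s_\sigma$ comes from the $L$-function and not from a ramified place. The next lemma lets us proceed without
knowing this. It is close in spirit to the non-vanishing results for compositions of intertwining operators
in Lapid-M\'\i nguez \cite{L-M}.

\begin{lemma}\label{local}
Let $\pi_1,\pi_2,\rho_1,\rho_2$ be irreducible representations of the local covers at a place $v$. Suppose
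that $\pi_1\subset\rho_1\times\pi_1'$ and $\pi_2\subset\pi_2'\times\rho_2$, with $\pi_1',\pi_2'$ of finite
length. Then at every point
$$\ord M_v(\pi_1,\pi_2;s)\ge\ord M_v(\rho_1,\rho_2;s).$$
\end{lemma}

\begin{proof}
We show that the order does not increase when $\pi_2$ is replaced by $\rho_2$. The replacement of $\pi_1$ by
$\rho_1$ is symmetric. We work with smooth vectors.

Let $a,c,a'$ be the sizes of the groups on which $\pi_1,\pi_2',\rho_2$ live. Evaluation at the identity,
followed by a suitable linear form on $\pi_2'$, gives a nonzero map $\ell:\pi_2\to\rho_2$. It is invariant
under the unipotent radical of type $(c,a')$, and equivariant for the last block up to a modulus character.
In particular its image is dense. Let $U$ be the unipotent radical of type $(c,a)$ in the upper left corner
of $G_{c+a+a'}$, and let $w$ be the permutation that exchanges these first two blocks. For a section $f$ of
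$\pi_1\nu^s\times\pi_2$ put
$$f'(h)=\int\limits_{U(F_v)}(1\otimes\ell)f\bigl(wu\diag(I_c,h)\bigr)\,du.$$
Up to a fixed power of $\nu(h)$, this is a section of $\pi_1\nu^s\times\rho_2$. For $\Re(s)$ large, Fubini's
theorem gives
\begin{equation}\label{stages}
(M_vf')(1)=(\ell\otimes1)(M_vf)(1).
\end{equation}

Let $h$ run over a chart of the flag variety of type $(a,a')$, lifted to the group. Then
$(u,h)\mapsto wu\diag(I_c,h)$ is an open immersion into the flag variety of type $(a,c+a')$. Indeed, it
parametrizes the subspaces of rank $a$ that are graphs over the subspaces in the chart. Take smooth
compactly supported functions $\phi_0(u)$ and $\phi(h)$ with $\int\phi_0=1$, and vectors $\xi_i\in\pi_i$.
There is an entire section $f$, supported on this open set, whose value at $wu\diag(I_c,h)$ is
$\phi_0(u)\phi(h)\,\xi_1\otimes\xi_2$. Then $f'$ is supported on the chart, where it equals
$\phi(h)\,\xi_1\otimes\ell(\xi_2)$.

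For each $s$ these sections $f'$ span a dense subspace. The leading Laurent coefficient of
$M_v(\pi_1,\rho_2;s)$ is a nonzero continuous intertwining operator, so its value at the identity is nonzero
on one of them. The lemma follows from \eqref{stages}.
\end{proof}

\begin{proposition}\label{prop2}
Let $\sigma$ be cuspidal, and let
$$\pi_1\subset\sigma\nu^{x_1}\times\cdots\times\sigma\nu^{x_a},\qquad
\pi_2\subset\sigma\nu^{y_1}\times\cdots\times\sigma\nu^{y_b}$$
be irreducible subrepresentations. Suppose that the $x_i,y_j$ are real, that $x_1<x_i$ for $i>1$, and that
$y_j<y_b$ for $j<b$. Then $M(\pi_1,\pi_2;s)$ has a simple pole at $s=s_\sigma+y_b-x_1$.
\end{proposition}

\begin{proof}
The operator is the restriction of a product of operators $M(\sigma,\sigma;s+x_i-y_j)$. At the given point
the argument is $s_\sigma$ for $(i,j)=(1,b)$ and is larger for all other pairs. So the pole is at most
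simple. Likewise $c^S(\pi_1,\pi_2;s)$ is $c^S(\sigma,\sigma;s+x_1-y_b)$ times a function that is finite and
nonzero at the point. By \eqref{order} and Lemma~\ref{local}, the order of $M(\pi_1,\pi_2;s)$ is at least
that of $M(\sigma,\sigma;s)$ at $s_\sigma$, which is one.
\end{proof}

We turn to Fourier coefficients. Let $\psi$ be a nontrivial character of $F\backslash\A$ composed with the
reduced trace of $D$, and write $[U]=U(F)\backslash U(\A)$. Let $N_m$ be the group of upper triangular
unipotent matrices in $G_m$. For a composition $\lambda$ of $m$ put
$$W_\lambda(\varphi)(g)=\int\limits_{[N_m]}\varphi(ug)\,\psi^{-1}\Bigl(\sum_iu_{i,i+1}\Bigr)\,du,$$
where $i$ runs over the indices that are not partial sums of $\lambda$. A representation is \emph{generic}
if $W_{(m)}$ is not identically zero on it.

The rational unipotent orbits of $G_m$ are indexed by the partitions of $m$, through the Jordan form over
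$D$, and are ordered by dominance. As in \cite{G}, let ${\mathcal O}(\pi)$ be the set of maximal orbits among
those whose associated Fourier coefficients are not identically zero on $\pi$.

\begin{lemma}\label{orbits}
The set ${\mathcal O}(\pi)$ consists of the maximal elements among the partitions obtained by reordering
the compositions $\lambda$ for which $W_\lambda$ is nonzero on $\pi$.
\end{lemma}

\begin{proof}
We use two results of Gomez-Gourevitch-Sahi \cite{G-G-S} and of
Gourevitch-Gustafsson-Kleinschmidt-Persson-Sahi \cite{GGKPS}. Both are stated for finite central covers of
arbitrary reductive groups in \cite{GGKPS}, Section 1. First, if the coefficient associated with an orbit
vanishes identically, then so does every degenerate coefficient with the same nilpotent element
(\cite{G-G-S}, Theorem C). Second, the coefficient associated with an orbit is given by sums and integrals of
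Levi-distinguished coefficients for the same or larger orbits (\cite{GGKPS}, Algorithm A). In $G_m$ every
nilpotent element is principal in a rational Levi subalgebra. So the Levi-distinguished coefficients are the
$W_\lambda$, up to rational conjugation.
\end{proof}

For $1\le j\le m$ let $U_j$ be the unipotent radical of type $(1^{j-1},m-j+1)$, and let $U_{m+1}=N_m$. Put
$\psi_j(u)=\psi(u_{1,2}+\cdots+u_{j-1,j})$ and
$$I_j(g)=\int\limits_{[U_j]}\varphi(ug)\,\psi_j^{-1}(u)\,du,\qquad
I_j^0(g)=\int\limits_{[U_{j+1}]}\varphi(ug)\,\psi_j^{-1}(u)\,du.$$
Thus $I_1=\varphi$ and $I_m=I_m^0=W_{(m)}(\varphi)$. The integral $I_j^0$ is the constant term of type
$(j,m-j)$ followed by the Whittaker coefficient on the first block. Since $D$ is a division algebra,
$G_{m-j}(F)$ is transitive on the nonzero vectors of $D^{m-j}$. Expansion along the $j$-th row therefore gives
\begin{equation}\label{expand}
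I_j(g)=I_j^0(g)+\sum_\gamma I_{j+1}\bigl(\diag(1,\ldots,1,\gamma)g\bigr),\qquad j<m,
\end{equation}
where $\gamma$ runs over $G_{m-j}(F)$ modulo the stabilizer of a nonzero vector. In particular cuspidal
representations are generic.

We define $J_j$ and $J_j^0$ in the same way from the opposite corner. They use the unipotent radicals $U'_j$
of type $(m-j+1,1^{j-1})$ and the last $j-1$ entries above the diagonal. So $J_j^0$ is the constant term of
type $(m-j,j)$ followed by the Whittaker coefficient on the last block. The analogue of \eqref{expand} is an
expansion along a column.

The following identity is the root exchange of \cite{F-G}, Section 3.1, carried out over $D$.

\begin{lemma}\label{exchange}
Write $m=a+c$ with $a,c\ge1$, and let $w$ be the permutation that conjugates $\diag(g_1,g_2)$ to
$\diag(g_2,g_1)$ for $g_1\in G_a$, $g_2\in G_c$. Let $L$ be the group of $a\times c$ matrices over $D$ whose
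last row is zero. Then for every automorphic form $\varphi$,
\begin{equation}\label{two}
I_a(g)=\int\limits_{L(\A)}J_a\left(\begin{pmatrix}1&\\ l&1\end{pmatrix}wg\right)dl,
\end{equation}
the integral being taken one row at a time.
\end{lemma}

\begin{proof}
Consider block matrices $\left(\begin{smallmatrix}1&y\\ l&u\end{smallmatrix}\right)$ with diagonal blocks of
sizes $c$ and $a$. After conjugation by $w$, the integral $I_a$ is taken over $u\in N_a$ and $l\in L$.

For $j=a,a-1,\ldots,2$, let $C_j$ be the unipotent group generated by $N_a$, the rows $1,\ldots,j-2$ of $l$,
and the columns $j+1,\ldots,a$ of $y$. Extend the Whittaker character of $N_a$ trivially to $C_j$. Row $j-1$
of $l$ and column $j$ of $y$ are abelian groups that normalize $C_j$ and fix this character. Their commutators
lie in the $(j-1,j)$ entry of $N_a$, and the character puts them in duality. These are the hypotheses of the
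root exchange lemma of Ginzburg-Rallis-Soudry (\cite{G-R-S}, Lemma 7.1), whose proof involves only Fourier
analysis on unipotent groups. The lemma replaces the compact integration over the row by a compact
integration over the column, followed by a convergent adelic integration over the row.

After the step $j=2$, the compact integration is over $N_a$ and the columns $2,\ldots,a$ of $y$. This is the
integral $J_a$.
\end{proof}

\section{Main Theorems}

\subsection{The discrete spectrum}\label{spectrum}
For $\sigma$ cuspidal and $b\ge1$, let
$$e(\sigma,b)=\bigl(\sigma\nu^{s_\sigma(1-b)/2},\ \sigma\nu^{s_\sigma(3-b)/2},\ \ldots,\ \sigma\nu^{s_\sigma(b-1)/2}\bigr).$$
We call the set of its entries, or a twist of that set by a power of $\nu$, a \emph{segment}.

\begin{theorem}\label{th1}
Let $\sigma$ be a cuspidal representation of $\tG_r$.
\begin{enumerate}
\item[(a)] The point $s_\sigma$ is the only pole of $M(\sigma,\sigma;s)$ with $\Re(s)>0$, and $n_0s_\sigma$
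is the largest real pole of $L^S(s,\sigma\times\sigma^\vee)$.
\item[(b)] For each $b\ge1$, the square integrable automorphic forms on $\tG_{rb}$ supported on the entries
of $e(\sigma,b)$ form an irreducible representation $\Delta(\sigma,b)$. Its only exponent is $e(\sigma,b)$,
and no logarithms occur in its constant terms.
\item[(c)] The genuine discrete spectrum of $\tG_m$ is the direct sum of the $\Delta(\sigma,b)$ with $rb=m$.
No two of these are nearly equivalent. In particular, multiplicity one and strong multiplicity one hold.
\end{enumerate}
\end{theorem}

\begin{proof}
Call a discrete representation \emph{pointed} if it satisfies three conditions. Its support consists of
representations $\sigma\nu^x$, for a single $\sigma$ and real numbers $x$. The largest of these numbers, $z$,
occurs once. Every exponent ends with $\sigma\nu^z$. Note that $z\ge0$, since the numbers $x$ add up to zero.

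\medskip
\noindent\emph{Step 1. If $\pi$ is pointed, then there is a pointed $\pi^+$ whose exponents are, up to one
common twist, of the form $(e,\sigma\nu^{z+s_\sigma})$ with $e$ an exponent of $\pi$.}

Let the support of $\pi$ have $b$ elements, and let $E(f,s)$ be the Eisenstein series attached to
$\sigma\nu^s\times\pi$. Its cuspidal components are sums of terms indexed by an exponent $e$ of $\pi$ and an
integer $0\le j\le b$. Such a term is obtained from the $e$-component of $f$ by moving $\sigma\nu^s$ past the
first $j$ entries $\sigma\nu^{x_i}$ of $e$. This is done by the operators $M(\sigma,\sigma;s-x_i)$, and by
their derivatives if logarithms are present.

For $j<b$ all these $x_i$ are less than $z$, so the term is holomorphic at $s=z+s_\sigma$. The terms with
$j=b$ are the cuspidal components of $M(\sigma,\pi;s)f$. By Proposition~\ref{prop2} they have a simple pole
at $z+s_\sigma$ for some $f$. By Lemma~\ref{MW}(a), $E(f,s)$ has a simple pole there, and its residues form a
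nonzero representation with exponents of the form $(e,\sigma\nu^{z+s_\sigma})$.

Twist by $\nu^{-c}$, where $c=(z+s_\sigma)/(b+1)>0$, so that $\R_{>0}$ acts trivially. At the interior nodes
this replaces $p_e(t)\le0$ by $p_e(t)-ct<0$. Hence the twisted residues are square integrable, and we take
for $\pi^+$ an irreducible summand. If no logarithms occur for $\pi$, then none occur for $\pi^+$.

\medskip
\noindent\emph{Step 2. Let $\pi$ be discrete and not cuspidal, and let $\rho$ be the last entry of one of its
exponents. Then there are discrete representations $\pi_i$ of smaller groups such that}
\begin{equation}\label{head}
\supp\pi=\{\rho\}+\sum_i\supp(\pi_i\nu^{c_i}),\qquad\Re(c_i)<0.
\end{equation}

We use the convexity argument of the Langlands classification. Let $m'$ be $m$ minus the size of $\rho$. For
each of the finitely many exponents $e$ of $\pi$ ending with $\rho$, let $\hat p_e$ be the least concave
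majorant of $p_e$ on $[0,m']$. Choose $e$ with $\hat p_e$ maximal for the pointwise order. Among the
exponents with this same majorant, choose $e$ so that $p_e=\hat p_e$ at as many nodes as possible. Let these
nodes be $0=t_0<\cdots<t_q=m'$. The function $\hat p_e$ is linear between them.

Take the constant terms of $\pi$ along the parabolic subgroup with these nodes. Project them to $\rho$ in the
last block, and to the generalized eigenspace of $\R_{>0}^{q+1}$ determined by $e$. Any exponent $e'$ of the
resulting forms is an exponent of $\pi$ that ends with $\rho$ and satisfies $p_{e'}(t_i)=\hat p_e(t_i)$ for
all $i$. Thus $\hat p_{e'}\ge\hat p_e$, and equality holds by maximality. By the second condition on $e$, we
have $p_{e'}<\hat p_e$ at all other nodes of $e'$ in $[0,m']$.

By Lemma~\ref{MW}(a), on the $i$-th block these forms are sums of square integrable forms multiplied by
$\nu^{c_i}$ and by polynomials in $\log\nu$. Here $\Re(c_i)$ is the slope of $\hat p_e$ on $[t_{i-1},t_i]$.
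The slopes are nonincreasing, and the first is $p_e(t_1)/t_1<0$. This proves \eqref{head}.

\medskip
\noindent\emph{Step 3. The support of a discrete representation is a segment.}

We argue by induction on $m$, and we may assume that $\pi$ is not cuspidal. By induction, \eqref{head} writes
the support as a sum of segments. One of them is $\{\rho\}$, where $\rho=\sigma_0\nu^z$ with $\sigma_0$
unitary and $z$ real. We have $z>0$ by Lemma~\ref{MW}(a). All the other segments have negative center.

Fix a unitary twist $\sigma'$ of a cuspidal representation $\sigma$. Let $P(X)=\sum X^x$, the sum being over
the elements $\sigma'\nu^x$ of the support with $x$ real. For a segment running from $\sigma'\nu^{x}$ up to
$\sigma'\nu^{x'}$, put $u=x'+s_\sigma/2$ and $l=x-s_\sigma/2$. Summing over the segments that belong to
$\sigma'$, we get
$$(X^{s_\sigma/2}-X^{-s_\sigma/2})P(X)=\sum(X^u-X^l).$$
By Lemma~\ref{MW}(b), $P(X)=P(X^{-1})$. Hence $\sum(X^u+X^{-u})=\sum(X^l+X^{-l})$, that is, the multisets
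$\{|u|\}$ and $\{|l|\}$ are equal.

A segment with negative center has $|l|>|u|$, so the largest $|u|$ is not attained on such a segment. It
follows that only $\sigma'=\sigma_0$ occurs, and that every segment other than $\{\rho\}$ has
$u<z+s_\sigma/2$. Since $\R_{>0}$ acts trivially on $\pi$, we have $\sigma_0=\sigma$. Thus $\rho$ is the
unique largest element of the support. As $\rho$ was the last entry of an arbitrary exponent, $\pi$ is pointed.

Let the support have $b$ elements, and apply Step 1 $b$ times. We obtain a discrete representation whose
support is a twist of
$$\supp\pi+\{\sigma\nu^{z+s_\sigma},\ldots,\sigma\nu^{z+bs_\sigma}\}.$$
By Lemma~\ref{MW}(b) its $b$ smallest elements are the mirror image of its $b$ largest. So $\supp\pi$ is a
segment.

Part (a) follows. Indeed, a pole at $s>0$ gives a discrete representation with support
$\{\sigma\nu^{\pm s/2}\}$, so $s=s_\sigma$. Proposition~\ref{prop1}(a) then gives $\alpha=n_0s_\sigma$.

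\medskip
\noindent\emph{Step 4. The space $\Delta(\sigma,b)$ is irreducible.}

Starting from $\sigma$ and applying Step 1 repeatedly, we find in $\Delta(\sigma,b)$ a nonzero
subrepresentation whose only exponent is $e(\sigma,b)$, without logarithms. So irreducibility will prove (b).

For $\lambda\in\C^b$ with $\sum\lambda_i=0$, let
$V(\lambda)=\sigma\nu^{\lambda_1}\times\cdots\times\sigma\nu^{\lambda_b}$. Let $\Lambda$ be the point at which
all $\lambda_i-\lambda_{i+1}$ equal $s_\sigma$, and let $w_0$ be the longest permutation. Put
$${\mathcal M}_b=\lim_{\lambda\to\Lambda}\ \prod_{i<b}(\lambda_i-\lambda_{i+1}-s_\sigma)\,M(w_0,\lambda):
V(\Lambda)\to V(-\Lambda),$$
and let $\Pi_b$ be its image.

Let $\theta_f$ be the pseudo-Eisenstein series attached to a Paley-Wiener section $f(\lambda)$.
Multiplication of $f$ by $(\lambda,\lambda)=\sum\lambda_i^2$ defines a self-adjoint operator $\Omega$, bounded
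above, on the closed span of the $\theta_f$. For $T>0$ we have (\cite{M-W2}, II.2.1 and III.1)
$$\langle e^{T\Omega}\theta_f,\theta_f\rangle=\int\limits_{\Re(\lambda)=\lambda^0}e^{T(\lambda,\lambda)}
\sum_{w\in S_b}\langle M(w,\lambda)f(\lambda),f(-w\bar\lambda)\rangle\,d\lambda,$$
with $\lambda^0$ far in the positive chamber.

Move each coordinate $\lambda_i-\lambda_{i+1}$ in turn to real part $3s_\sigma/4$. Throughout,
$\Re(\lambda_i-\lambda_j)\ge3s_\sigma/2$ for $j>i+1$. So by (a) the only singularities we meet are the simple
poles along $\lambda_i-\lambda_{i+1}=s_\sigma$, and Lemma~\ref{MW}(c) justifies the shifts. Only $w_0$
contributes a residue in all $b-1$ coordinates. In every other term $\Re(\lambda)$ is shorter than $\Lambda$,
because the fundamental weights have positive inner products. Therefore
$$\lim_{T\to\infty}e^{-T(\Lambda,\Lambda)}\langle e^{T\Omega}\theta_f,\theta_f\rangle
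=C\,\langle{\mathcal M}_bf(\Lambda),f(\Lambda)\rangle,\qquad C>0.$$
By the spectral theorem, the limit is the squared norm of the projection of $\theta_f$ to the eigenspace
$\Omega=(\Lambda,\Lambda)$. Hence the form $\langle{\mathcal M}_bf,f\rangle$ on $V(\Lambda)$ is positive
semidefinite. It makes $\Pi_b$ a unitary representation, whose completion is isomorphic to that eigenspace.
The eigenspace contains $\Delta(\sigma,b)$, in view of its support. So it suffices to prove that $\Pi_b$ is
irreducible.

To do so we use the positivity just established, with $2b$ in place of $b$. Let ${\mathcal R}$ be the residue
of $M(\Pi_b,\Pi_b;s)$ at $s=bs_\sigma$. Factoring the longest permutation gives
${\mathcal M}_{2b}={\mathcal R}\circ({\mathcal M}_b\times{\mathcal M}_b)$. The second factor maps onto
$\Pi_b\nu^{bs_\sigma/2}\times\Pi_b\nu^{-bs_\sigma/2}$. If $f'$ is the image of $f$ under it, then
$$\langle{\mathcal R}f',f'\rangle=\langle{\mathcal M}_{2b}f,f\rangle\ge0,$$
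where the first pairing is formed with the inner product of $\Pi_b$.

Suppose that $\Pi_b$ has two orthogonal irreducible summands $\pi_1,\pi_2$. If $f'$ is induced from
$\pi_1\otimes\pi_2$, then ${\mathcal R}f'$ is induced from $\pi_2\otimes\pi_1$, and so
$\langle{\mathcal R}f',f'\rangle=0$. By the Cauchy-Schwarz inequality ${\mathcal R}f'=0$. But
$\pi_1,\pi_2\subset V(-\Lambda)$, so $M(\pi_1,\pi_2;s)$ has a simple pole at $bs_\sigma$ by
Proposition~\ref{prop2}. This contradiction proves (b).

\medskip
\noindent\emph{Step 5. Proof of {\rm(c)}.}

The decomposition follows from Steps 3 and 4. Let $\pi=\Delta(\sigma,b)$. Then $L^S(s,\pi\times\pi^\vee)$ is
a product of shifts of $L^S(s,\sigma\times\sigma^\vee)$. By (a) it has a pole at $n_0bs_\sigma$, and it is
finite and nonzero at all larger real points.

Suppose that $\pi'=\Delta(\sigma',b')$ is nearly equivalent to $\pi$. Then $bs_\sigma=b's_{\sigma'}$, and by
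\eqref{order} the operator $M(\pi,\pi';s)$ has a pole at this point. It is the restriction of a product of
operators $M(\sigma,\sigma';\cdot)$, whose arguments there are at least
$$bs_\sigma-\frac{(b-1)s_\sigma}{2}-\frac{(b'-1)s_{\sigma'}}{2}=\frac{s_\sigma+s_{\sigma'}}{2}>0.$$
Proposition~\ref{prop1}(b) gives $\sigma=\sigma'$, and then $b=b'$.
\end{proof}

\subsection{The unipotent orbits}\label{coefficients}
Theorem~\ref{th1} determines all constant terms of $\Delta(\sigma,b)$. Such a term is zero unless its type is
$(rb_1,\ldots,rb_q)$ with $\sum b_i=b$. In that case its restrictions to the Levi subgroup form the space
\begin{equation}\label{constant}
\delta^{1/2}\bigotimes_{i=1}^q\Delta(\sigma,b_i)\nu^{c_i},\qquad
c_i=\frac{s_\sigma}{2}\Bigl(\sum_{j<i}b_j-\sum_{j>i}b_j\Bigr).
\end{equation}
Indeed, the constant term is nonzero, and its only exponent is $e(\sigma,b)$, without logarithms. By
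Lemma~\ref{MW}(a) it is square integrable on each block once the twists are removed. So it lies in the space
\eqref{constant}, which is irreducible. It remains to decide which Speh representations are generic.

\begin{theorem}\label{th2}
Let $\sigma$ be a cuspidal representation of $\tG_r$. Then $k=d/s_\sigma$ is a positive integer, and
$\Delta(\sigma,b)$ is generic if and only if $b\le k$. More generally, $W_\lambda$ is nonzero on
$\Delta(\sigma,b)$ if and only if every part of $\lambda$ is divisible by $r$ and is at most $rk$. If
$b=qk+b_0$ with $0\le b_0<k$, then ${\mathcal O}(\Delta(\sigma,b))$ consists of the single orbit
$$\bigl((rk)^q,\ rb_0\bigr).$$
\end{theorem}

\begin{proof}
Write $s=s_\sigma$. Suppose that $\Delta(\sigma,b)$ is generic. We shall prove two assertions.
\begin{enumerate}
\item[(i)] If $\Delta(\sigma,b+1)$ is not generic, then $sb=d$.
\item[(ii)] In all cases $sb\le d$.
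\end{enumerate}
Put $a=rb$ and $m=r(b+1)$, and let $\varphi$ run over $\Delta(\sigma,b+1)$. By \eqref{constant}, neither
$I_a^0$ nor $J_a^0$ vanishes for all $\varphi$. Below, $1_j$ denotes the identity matrix of size $j$.

To prove (i), observe that $I_j^0=J_j^0=0$ for $a<j\le m$. For $j<m$ the constant terms involved are zero,
and for $j=m$ this is the hypothesis. By \eqref{expand} and its analogue, $I_a=I_a^0$ and $J_a=J_a^0$. So
\eqref{two} becomes
\begin{equation}\label{twoways}
I_a^0(g)=\int\limits_{L(\A)}J_a^0\left(\begin{pmatrix}1_r&\\ l&1_a\end{pmatrix}wg\right)dl.
\end{equation}
Replace $g$ by $\diag(1_a,t1_r)g$ with $t\in\R_{>0}$, and put $T=\nu(t1_r)=t^{r/d}$. By \eqref{constant}, the
left side is multiplied by $T^{(sb-da)/2}$. On the right, conjugation by $w$ turns the matrix into
$\diag(t1_r,1_a)$. Moving it past $l$ replaces $l$ by $lt$, and the change of variables contributes
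$t^{-r(a-1)}=T^{-d(a-1)}$. It then acts on $J_a^0$ by $T^{(da-sb)/2}$. Since \eqref{twoways} is not
identically zero,
$$\frac{sb-da}{2}=\frac{da-sb}{2}-d(a-1).$$
This says that $sb=d$.

To prove (ii), suppose that $sb>d$, and fix $\varphi$ with $J_a^0\ne0$. Let $G^1$ be the kernel of $\nu$ in
$G_m(\A)$. Let $\Phi\ge0$ be a continuous compactly supported function on the row vectors $D_\A^m$. For
$t\ge1$ put
$$Z(t)=\int\limits_{G_m(F)\backslash G^1}|\varphi(g)|^2\sum_{0\ne\xi\in D^m}\Phi(t^{-1}\xi g)\,dg.$$
We bound $Z(t)$ from above and from below.

An element of a Siegel set is the product of $y=\diag(y_1,\ldots,y_m)$ and an element of a fixed compact set,
where $y_i\in\R_{>0}$, $y_i\gg y_{i+1}$ and $\prod y_i=1$. At such an element the sum over $\xi$ is
$$\ll\prod_{i=1}^m\Bigl(1+\frac{t}{y_i}\Bigr)\ll t^m\max_{0\le i<m}\,y_1\cdots y_i.$$
Write characters of the torus as $y^\chi=\prod y_j^{\chi_j}$ with $\sum\chi_j=0$. Such a character is
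integrable over the region $y_i\gg y_{i+1}$ if all the partial sums $\chi_1+\cdots+\chi_p$, $0<p<m$, are
negative.

Let $\delta_0$ be the modulus character of the minimal parabolic subgroup. The bound for an automorphic form
in terms of its exponents (\cite{M-W2}, I.4.1) gives $|\varphi|^2\delta_0^{-1}\ll y^{\chi+\mu}$. Here $\chi$
is twice the exponent $e(\sigma,b+1)$, and $\mu$ is any real combination of the roots of $G_r^{\,b+1}$. At
$p=rj$ the partial sum of $\chi+\mu$ is
$$-\frac sd\,rj(b+1-j).$$
The partial sum at $p=rj$ of the character $y_1\cdots y_i$ is at most
$$\frac{p(m-p)}{m}=\frac{rj(b+1-j)}{b+1}.$$
Since $s/d>1/(b+1)$, the total is negative for $1\le j\le b$. At the other values of $p$ we make it negative
by the choice of $\mu$. Hence
\begin{equation}\label{upper}
Z(t)\ll t^m.
\end{equation}

For the lower bound, let $\xi_0=(0,\ldots,0,1)$. Its stabilizer is $G_{m-1}U_2'$, and the sum over $\xi$
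unfolds to give
$$Z(t)=\int\limits_{G_{m-1}(F)U'_2(F)\backslash G^1}|\varphi(g)|^2\,\Phi(t^{-1}\xi_0g)\,dg.$$
Apply Parseval's identity to the expansion along the last column, discard $|J_1^0|^2$, and unfold the sum
involving $|J_2|^2$. The function $\Phi(t^{-1}\xi_0g)$ is left invariant under the adelic stabilizer of
$\xi_0$, so we may repeat this with the preceding columns. At the $a$-th step we keep only $|J_a^0|^2$. All the
terms are nonnegative, and we get
$$Z(t)\ge Z_a(t):=\int\limits_{G_r(F)U'_{a+1}(\A)\backslash G^1}|J_a^0(g)|^2\,\Phi(t^{-1}\xi_0g)\,dg.$$
Choose $\Phi$ so that $Z_a(1)>0$.

Now replace $g$ by $hg$, where $h=\diag(t^{-b}1_r,t1_a)\in G^1$. This removes $t$ from the argument of $\Phi$
and multiplies the measure by $\delta(h)^{-1}$, where $\delta$ is the modulus character of type $(r,a)$. By
\eqref{constant}, it multiplies $|J_a^0|^2$ by
$$\delta(h)\,\nu(t^{-b}1_r)^{-sb}\,\nu(t1_a)^{s}=\delta(h)\,t^{as(b+1)/d}=\delta(h)\,t^{msb/d}.$$
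Thus $Z(t)\ge t^{msb/d}Z_a(1)$. As $sb>d$, this contradicts \eqref{upper} for large $t$, and (ii) is proved.

The representation $\Delta(\sigma,1)=\sigma$ is generic, and by (ii) $\Delta(\sigma,b)$ is not generic for
$b>d/s$. Let $k$ be the least positive integer such that $\Delta(\sigma,k+1)$ is not generic. By (i),
$k=d/s$. So $\Delta(\sigma,b)$ is generic exactly when $b\le k$.

The coefficient $W_\lambda$ is the constant term of type $\lambda$ followed by the Whittaker coefficient on
each block. So \eqref{constant} gives the stated criterion for its non-vanishing. The partition
$((rk)^q,rb_0)$ satisfies the criterion and dominates every partition of $rb$ with parts at most $rk$. The
last assertion now follows from Lemma~\ref{orbits}.
\end{proof}

Finally, let $n=1$. By \cite{Ba} and \cite{B-R}, each discrete representation $\pi$ of $G_m(\A)$ has a
Jacquet-Langlands transfer. This is a discrete representation $\Delta(\tau,c)$ of $GL_{md}(\A)$ which agrees
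with $\pi$ at the places where $D$ splits.

\begin{corollary}\label{cor}
Let $\pi$ be a discrete representation of $GL_m(D_\A)$ with transfer $\Delta(\tau,c)$, where $\tau$ is
cuspidal on $GL_N(\A)$. Write $m=qN+m_0$ with $0\le m_0<N$. Then ${\mathcal O}(\pi)$ consists of the single
orbit $(N^q,m_0)$. In particular $\pi$ is generic if and only if $c\le d$.
\end{corollary}

\begin{proof}
Write $\pi=\Delta(\sigma,b)$ with $\sigma$ on $G_r(\A)$. The largest real pole of $L^S(s,\pi\times\pi^\vee)$
is $bs_\sigma$, by Step 5 above. Computed from the transfer it is $c$, by \cite{J-S}. So $c=bd/k$ and
$N=md/c=rk$. Now apply Theorem~\ref{th2}.
\end{proof}

When $d$ divides $c$, the representation $\pi$ is one of those studied in \cite{C2}, and the orbit is the
rectangle $(N^{c/d})$. For general $n$, Theorem~\ref{th2} shows that every cuspidal $\sigma$ gives rise to
discrete representations $\Delta(\sigma,qk)$ with rectangular orbits $((rk)^q)$, for all $q\ge1$.

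\end{document}
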